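\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\def\mR{\mathbb{R}}
\def\mRd{\mathbb{R}^d}
\def\mRdp{\mathbb{R}^{d+1}}
\def\eps{\varepsilon}
\def\vp{\varphi}
\def\vt{\vartheta}
\def\cS{\mathcal{S}}
\def\cB{\mathcal{B}}
\def\sB{\mathsf{B}}
\def\w{\mathrm{w}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\arcosh}{arcosh}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Nonlocal minimal surfaces near the classical limit]{Nonlocal minimal surfaces near the classical limit: size of stickiness and boundary regularity}
\author{Claude}
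\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the boundary behavior of nonlocal minimal surfaces of order $s$ close to $1/2$, in every dimension and without a graph assumption. We prove that the size $J_s$ of the region where the surface sticks to its container satisfies $J_s^{1-2s}\to\kappa$ as $s\to\frac12^-$, where $\kappa\in[0,1]$ is given explicitly by the normal vector of the limiting classical minimal surface. Thus stickiness persists wherever that surface forms an angle with the exterior datum, but it is exponentially small unless the surface is tangent to the container. We also identify the boundary layer at all intermediate scales. Moreover, we prove a nonlocal counterpart of the Hardt--Simon theorem: for $s$ close to $1/2$, at every boundary point the surface either sticks or is tangent to the datum to order $1+\alpha$, and it has no interior singularities nearby. The results explain the fading of stickiness seen in finite element computations.
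\end{abstract}

\section{Introduction}\label{sec:intro}

Interfaces governed by long-range interactions are described by the fractional perimeter of order $s\in(0,1/2)$, whose minimizers were introduced by Caffarelli, Roquejoffre and Savin \cite{CRS}. As $s\to\frac12^-$ these minimizers converge to classical minimal surfaces \cite{ADM,CV11}, and in the interior they inherit the classical regularity theory \cite{CV13}. At the boundary the two theories differ. A classical minimal graph over a mean convex domain attains its boundary values \cite{JS}, whereas a nonlocal one typically jumps \cite{DSV17,DSV20a}. This phenomenon is called \emph{stickiness}.

Our purpose is to find out how the nonlocal boundary behavior turns into the classical one. To motivate the question, let $\Omega\subset\mRd$ be a bounded domain and let $u_s$ be the nonlocal minimal graph with exterior datum $g$. It is the solution of
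\begin{equation}\label{eq:graph}
\mathrm{P.V.}\int_{\mRd}G_s\Big(\frac{u_s(x)-u_s(y)}{|x-y|}\Big)\frac{dy}{|x-y|^{d+2s}}=0\ \text{ in }\Omega,\qquad u_s=g\ \text{ in }\Omega^c,
\end{equation}
where $G_s(\rho)=\int_0^\rho(1+r^2)^{-(d+1+2s)/2}dr$. Borthagaray, Li and Nochetto \cite{BLN19} proved the convergence of a finite element method for \eqref{eq:graph}. They also showed that, on fixed $H^1$ functions, its weak form tends to the classical one as $s\to\frac12^-$. In their computations the jump fades as $s$ grows, and on part of the boundary one cannot tell whether it is small or absent.

We answer this with a formula. Suppose that the classical minimal graph $u_*$ with boundary values $g$ is of class $C^1(\overline\Omega)$, and let $j_s$ be the jump of $u_s$ across $\partial\Omega$. Then, uniformly on $\partial\Omega$,
\begin{equation}\label{eq:law}
\lim_{s\to\frac12^-}|j_s|^{1-2s}=\frac{|\nu_*-\nu_g|^2}{|\nu_\w-\nu_g|^2}.
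\end{equation}
Here $\nu_*$ and $\nu_g$ are the upward unit normals to the graphs of $u_*$ and $g$. The vector $\nu_\w$ is the unit normal to the wall $\partial\Omega\times\mR$, oriented outwards if $u_*$ rises above $g$ as one enters $\Omega$ and inwards otherwise. Hence, for $s$ close to $1/2$, the graph jumps at every point where $\nabla u_*\neq\nabla g$, and the jump has size $e^{-(c+o(1))/(1-2s)}$ with an explicit $c>0$.

Formula \eqref{eq:law} is a special case of Theorem~\ref{thm:law}, which holds for arbitrary $s$-minimal sets in a $C^{1,1}$ container with a transversal $C^{1,1}$ datum. Our second main result, Theorem~\ref{thm:regularity}, concerns a fixed $s$ close to $1/2$ in the same generality. At \emph{every} point where the datum meets the container, the surface either sticks or is pointwise $C^{1,\alpha}$ and tangent to the datum. Furthermore, the surface has no interior singularities near such points. There is no restriction on the dimension, although singular minimizing cones exist in $\mR^8$ \cite{DW,NP}. This is a nonlocal counterpart of the boundary regularity theorem of Hardt and Simon \cite{HS}.

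Both theorems come from one mechanism. Let $\vt(\tau)$ be the angle between the surface and the datum at distance $\tau$ from the boundary. The datum contributes to the nonlocal mean curvature, and the surface must bend to compensate. To leading order in $1-2s$, the balance reads
\begin{equation}\label{eq:ode}
\tau\vt'(\tau)=-(1-2s)\tan\frac{\vt(\tau)}2,\qquad\text{that is,}\qquad \tau^{1-2s}\sin^2\frac{\vt(\tau)}2=\text{constant}.
\end{equation}
As $\tau$ decreases, the surface therefore turns slowly until it meets the wall. We convert \eqref{eq:ode} into barriers that are accurate over the roughly $(1-2s)^{-1}$ dyadic scales involved, uniformly for small angles.

We next recall earlier work. Stickiness was discovered by Dipierro, Savin and Valdinoci \cite{DSV17} by means of barriers. They showed that in the plane a perturbation of size $\delta$ of a flat datum produces a jump of at least $\delta^{(2+\epsilon_0)/(1-2s)}$, and they noted that this exponent diverges as $s\to\frac12^-$. This is the closest antecedent of \eqref{eq:law} that we know. The same authors proved that graphs are continuous up to $\partial\Omega$ from inside \cite{DSV16}. They also proved that a graph which does not jump is differentiable: for $d=1$ in \cite{DSV20a}, for $d=2$ in \cite{DSV20b}, and for all $d$, with flat boundary and datum, in \cite{DSV26}. These theorems hold for all $s$ but use the graph structure. The idea of obtaining such a dichotomy by an improvement of flatness is taken from them. Caffarelli, De Silva and Savin \cite{CDS} proved that a sticking surface leaves the wall in a $C^{1,\frac12+s}$ way, and further numerical experiments can be found in \cite{BLN22}. Our compactness arguments follow Caffarelli and Valdinoci \cite{CV13}. Our theorems are confined to $s$ near $1/2$, and the threshold is not explicit.

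The paper is organized as follows. Section~\ref{sec:formulation} sets up the problem, and Section~\ref{sec:convergence} identifies its blow-up limits. Section~\ref{sec:barrier} constructs the barrier. Sections~\ref{sec:size} and~\ref{sec:regularity} contain the two main theorems, and Section~\ref{sec:numerics} returns to the experiments of \cite{BLN19}. Two technical proofs are given in the appendices.

\section{Formulation of the problem}\label{sec:formulation}

Throughout, $d\ge1$, $s\in[1/4,1/2)$ and
\[
\eps:=1-2s.
\]
For $A,A',E\subset\mRdp$ and an open set $O$, we write
\[
L_s(A,A')=\iint_{A\times A'}\frac{dx\,dy}{|x-y|^{d+1+2s}},\qquad P_s(E,O)=L_s(E\cap O,E^c)+L_s(E\setminus O,O\setminus E).
\]
Inclusions between sets hold up to null sets. The boundary $\partial E$ consists of the points all of whose neighborhoods meet both $E$ and $E^c$ in positive measure. We say that $A_k\to A$ \emph{uniformly} if each compact subset of the interior of $A$ lies in $A_k$ for large $k$, and the same is true for the complements.

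\begin{Definition}[$s$-minimal set]
A set $E$ is $s$-minimal in an open set $U$ if, for every ball $B$, the quantity $P_s(E,U\cap B)$ is finite and does not decrease when $E$ is modified inside $U\cap B$.
\end{Definition}

In particular, for every bounded set $A\subset U\setminus E$ the interaction $L_s(A,E)$ is finite and
\begin{equation}\label{eq:add}
L_s(A,E)\le L_s(A,E^c\setminus A).
\end{equation}

\subsection{The Plateau problem}
We fix $\omega_0\in(0,\pi/2)$, a \emph{container} $U$ and a \emph{datum} $D$, and assume that
\begin{equation}\label{eq:assumptions}
\begin{aligned}
&U,D\subset\mRdp\text{ are open with $C^{1,1}$ boundaries, and }\Gamma:=\partial U\cap\partial D\text{ is compact;}\\
&\text{the angle $\omega(p)$ between their outer normals at $p\in\Gamma$ lies in }[\omega_0,\pi-\omega_0].
\end{aligned}
\end{equation}
A \emph{solution of order $s$} is a set $E$ that is $s$-minimal in $U$ and coincides with $D$ outside $U$. It need not be unique. If $U=\Omega\times\mR$ and $D$ is the subgraph of $g$, then the subgraph of $u_s$ is a solution; see \cite[Section 2 and Appendix A]{BLN19}.

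\begin{Definition}[size of stickiness]
For a solution $E$ and $p\in\Gamma$ we set
\[
J_E(p)=\min\{1,\dist(p,\partial E\cap U)\}.
\]
The point $p$ is \emph{sticky} if $J_E(p)>0$. Equivalently, $E$ coincides near $p$ with $D\cup U$ or with $D\setminus U$.
\end{Definition}

\subsection{Wedges and normalized solutions}
We write $x=(x_1,x'',z)\in\mR\times\mR^{d-1}\times\mR$ and $\zeta=x_1+iz$. At $p\in\Gamma$ we use an orthonormal frame in which the tangent half-spaces of $D$ and $U$ are
\[
D_0=\{z<0\},\qquad U_\omega=\{\omega-\pi<\arg\zeta<\omega\},\qquad\omega=\omega(p).
\]
We call $\partial U_\omega$ the \emph{wall} and $\{\zeta=0\}$ the \emph{edge}. For $\beta\in[\omega-\pi,\omega]$ we define
\[
W_\beta=\{-\pi<\arg\zeta<\beta\},\qquad
\beta^\w=\begin{cases}\omega&\text{if }\beta\ge0,\\ \omega-\pi&\text{if }\beta<0.\end{cases}
\]
Every wedge $W_\beta$ coincides with $D_0$ outside $U_\omega$. The wedge $W_0=D_0$ is flat, whereas $W_\omega$ and $W_{\omega-\pi}$ are sticky. We fix an exponent $\alpha\in(0,1)$.

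\begin{Definition}[normalized solutions]
Let $\delta,\lambda>0$. We write $F\in\cS(\delta,\lambda)$ if there are an order $s$ with $\eps\le\delta$, an angle $\omega\in[\omega_0,\pi-\omega_0]$ and a diffeomorphism $\Phi$ of $\mRdp$ such that
\begin{equation}\label{eq:Phi}
\|D\Phi-I\|_{L^\infty}\le\delta,\qquad|D\Phi(x)-D\Phi(y)|\le\lambda\min\{|x-y|,|x-y|^\alpha\},
\end{equation}
the set $\Phi(F)$ is $s$-minimal in $\Phi(U_\omega\cap B_{1/\delta})$, and $F=D_0$ in $B_{1/\delta}\setminus U_\omega$. We call $F$ \emph{centered} if $\Phi(0)=0$ and $D\Phi(0)=I$.
\end{Definition}

\begin{Remark}[invariances]\label{rem:symmetry}
If $F\in\cS(\delta,\lambda)$ and $r\le1$, then $F/r\in\cS(\delta,r^\alpha\lambda)$. The class is also preserved by taking the complement and reflecting $z\mapsto-z$. This operation replaces $\omega$ by $\pi-\omega$ and $W_\beta$ by $W_{-\beta}$. Thus each inner bound for $F$ has a corresponding outer bound.
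\end{Remark}

\begin{Lemma}[straightening]\label{lem:straight}
There is $\rho_0=\rho_0(U,D)>0$ with the following property. If $E$ is a solution, $p\in\Gamma$ and $\rho\le\rho_0$, then $(E-p)/\rho=\Phi(F)$ for a centered $F\in\cS(\delta,\delta)$ with $\delta=\max\{\rho^{1/3},\eps\}$.
\end{Lemma}
\begin{proof}
Let $p=0$, and let $d_U$ and $d_D$ be the signed distance functions, positive in $U$ and outside $D$ respectively. The $C^{1,1}$ map $x\mapsto((d_U+d_D\cos\omega)/\sin\omega,\,x'',\,d_D)$ has differential $I$ at $0$, and it locally sends $U$ to $U_\omega$ and $D$ to $D_0$. Let $\Phi_0$ be its local inverse. Take a cutoff $\chi$ equal to $1$ in $B_1$ and supported in $B_2$, and set $\Phi(x)=x+\chi(\rho^{1/3}x)(\Phi_0(\rho x)/\rho-x)$. Then $|D^2\Phi|\le C\rho$ and $|D\Phi-I|\le C\rho^{2/3}$, which implies \eqref{eq:Phi} for small $\rho$.
\end{proof}

\section{Convergence to classical minimal surfaces}\label{sec:convergence}

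We need convergence up to the wall. The following lemma is a variant of known results \cite{ADM,CV11}; see \cite{DPPP} for $\Gamma$-convergence with a fixed exterior datum. We prove it in Appendix~\ref{app:compactness}. The classical perimeter is denoted by $P$.

\begin{Lemma}[compactness]\label{lem:compact}
Let $V,Z\subset\mRdp$ be open sets with $C^{1,1}$ or empty boundary. Let $s_k\to\frac12$ and $R_k\to\infty$, and let $\Phi_k$ be diffeomorphisms with $\|D\Phi_k-I\|_{L^\infty}\to0$. Suppose that $F_k=Z$ in $B_{R_k}\setminus V$ and that $\Phi_k(F_k)$ is $s_k$-minimal in $\Phi_k(V\cap B_{R_k})$. Then a subsequence of $F_k$ converges, in $L^1_{\rm loc}$ and uniformly, to a set $F$ of locally finite perimeter. Moreover, $F=Z$ outside $V$, and
\begin{equation}\label{eq:classical}
P(F,B)\le P(F',B)\quad\text{for all balls $B$ and all $F'$ with }F'\triangle F\subset V,\ F'\triangle F\Subset B.
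\end{equation}
\end{Lemma}

In a half-space the possible limits can be listed in every dimension.

\begin{Lemma}[minimizers in a half-space]\label{lem:halfspace}
Let $V=U_\omega$, and let $F$ satisfy \eqref{eq:classical} with $F=Z$ outside $V$.
\begin{enumerate}
\item[(a)] If $Z=D_0$, then $F=W_\beta$ for some $\beta\in[\omega-\pi,\omega]$.
\item[(b)] If $Z=\emptyset$ or $Z=\mRdp$, then $\partial F$ is empty or is a hyperplane parallel to the wall.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $T$ be the restriction to $\overline V$ of the boundary current of $F$. It has multiplicity one. Its boundary is the edge in case (a) and is zero in case (b). The current $T$ minimizes area in all of $\mRdp$. Indeed, projecting a competitor onto the convex set $\overline V$ does not increase its mass. The projected competitor is obtained by adding to $\chi_F$ an integer-valued $BV$ function with compact support in $\overline V$. Truncating the sum to $[0,1]$ does not increase the mass either, and it produces a set admissible in \eqref{eq:classical}.

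Comparison with $F\setminus(V\cap B_R)$ shows that the mass of $T$ in $B_R$ is at most $CR^d$. Radial vector fields are tangent to the edge, so the monotonicity formula holds at the origin. Hence the blow-ups and blow-downs of $T$ are minimizing cones of the same kind.

In case (a) we use the theorem of Hardt and Simon \cite{HS}. It states that, near a point of a smooth multiplicity one boundary, an area minimizing current of codimension one is either a $C^1$ hypersurface with boundary, or a smooth hypersurface with multiplicities $m$ and $m-1$, $m\ge2$, on the two sides of the boundary. The second case is excluded here, so our cones are half-hyperplanes. Thus $T$ has density $1/2$ both at $0$ and at infinity. By monotonicity it is a cone, hence a half-hyperplane, and $F$ is a wedge.

In case (b), a minimizing cone contained in a half-space is a hyperplane \cite[Chapter 15]{Giusti}. If $T\ne0$, it therefore has density $1$ at infinity. By monotonicity it is a hyperplane, which lies in $\overline V$.
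\end{proof}

\begin{Corollary}[blow-up limits]\label{cor:wedge}
Let $F_k\in\cS(\delta_k,1)$ with $\delta_k\to0$. Along a subsequence, $\omega_k\to\omega$ and $F_k$ converges to a wedge $W_\beta$, in $L^1_{\rm loc}$ and uniformly.
\end{Corollary}
\begin{proof}
Compose $\Phi_k$ with the shear that preserves $z$ and maps $U_\omega$ onto $U_{\omega_k}$. Then apply Lemmas~\ref{lem:compact} and~\ref{lem:halfspace}.
\end{proof}

\section{A spiral barrier}\label{sec:barrier}

Fix $\eta\in(0,1/8]$. In this section and in Appendix~\ref{app:curvature}, the constants $c,C>0$ depend only on $d,\omega_0,\alpha,\eta$, and $\eps$ is small in terms of these. Terms written $o(1)$ tend to zero with $\eps$, uniformly in all other parameters.

Let $A\subset\mR^m$ have a $C^{1,1}$ boundary near $x\in\partial A$, with tangent half-space $\Pi$. We define the scaled nonlocal mean curvature and its absolute version by
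\[
H[A](x)=\eps\,\mathrm{P.V.}\!\int\frac{\chi_{A^c}-\chi_A}{|x-y|^{m+2s}}\,dy=2\eps\int\frac{\chi_\Pi-\chi_A}{|x-y|^{m+2s}}\,dy,\qquad
\overline H[A](x)=2\eps\int_{A\triangle\Pi}\frac{dy}{|x-y|^{m+2s}}.
\]

\subsection{The planar profile}
Take an angle $b$ with
\begin{equation}\label{eq:b}
0<|b|\le(1-4\eta)|b^\w|,
\end{equation}
and define $\mu$, $\Lambda$ and $\tau_0$ by
\begin{equation}\label{eq:tau0}
\mu=1-\eta\sign b,\qquad\Lambda=\eta|b|,\qquad\tau_0^{\mu\eps}=\frac{\sin^2(b/2)}{\sin^2(b^\w/2)}.
\end{equation}
Then $\tau_0\le e^{-c/\eps}$. Let $\vp$ be the continuous function on $(0,\infty)$ that equals $b^\w$ on $(0,\tau_0]$, is constant on $[1,\infty)$, and solves
\[
\tau\vp'(\tau)=-\eps\,m(\tau)\tan\frac{\vp(\tau)}2\quad\text{in }(\tau_0,1).
\]
Here $m=\mu$, except that $m=3$ on $(\tau_0,2\tau_0)$ when $b<0$. Since $(\log\sin^2(\vp/2))'=-\eps m/\tau$, we have
\begin{equation}\label{eq:phi}
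\sin^2\frac{\vp(\tau)}2=(1+O(\eps))\min\Big\{\sin^2\frac{b^\w}2,\ \tau^{-\mu\eps}\sin^2\frac b2\Big\},\qquad0<\tau\le1.
\end{equation}
The function $|\vp|$ is nonincreasing, and for all $\rho,\tau>0$
\begin{equation}\label{eq:phi-bounds}
\tfrac12|b|\le|\vp(\rho)|\le C|\vp(\tau)|\max\{1,(\tau/\rho)^{1/2}\},\qquad\vp=(1+o(1))\,b\ \text{ on }[\eps,\infty).
\end{equation}

We add a small constant curvature, which will absorb the errors due to localization. Set
\[
\vt(\tau)=\begin{cases}0&\text{if }\tau\le0,\\ \vp(\tau)+\Lambda(\min\{\tau,1\}-\tau_0)_+&\text{if }\tau>0,\end{cases}
\qquad\gamma(\tau)=\int_0^\tau e^{i\vt(\rho)}d\rho.
\]
For $\tau>\tau_0$ the angle $\vt(\tau)$ lies strictly between $0$ and $b^\w$. For $b<0$ this follows from \eqref{eq:phi-bounds}. For $b>0$ it holds because $\vt$ is convex on $[\tau_0,1]$ and $\vt(1)\le(1+\eta)b<\omega$. All tangents of $\gamma$ thus lie in an arc of length at most $\pi-\omega_0$, whence
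\begin{equation}\label{eq:chord}
|\gamma(t)-\gamma(\tau)|\ge c|t-\tau|.
\end{equation}

The curve $\gamma$ follows the datum, runs along the wall for a length $\tau_0$, and then enters $U_\omega$. For $\tau>\tau_0$ its distance to the wall, $\int_0^\tau\sin(\omega-\vt)$, is strictly increasing and at least $c(\tau-\eps)$. Let $\sB\subset\mathbb C$ be the region to the right of $\gamma$. It coincides with $D_0$ outside $U_\omega$, and its part in $U_\omega$ is $\{\gamma(\tau)-te^{i\omega}:\tau>\tau_0,\ t>0\}$.

The next lemma makes \eqref{eq:ode} rigorous. It is proved in Appendix~\ref{app:curvature}.

\begin{Lemma}[curvature of the profile]\label{lem:curvature}
Let $\tau_0<\tau\le1/2$ and $M=\eps|\vp(\tau)|\tau^{-2s}+\Lambda$. Then
\[
H[\sB](\gamma(\tau))\le-cM,\qquad\overline H[\sB](\gamma(\tau))\le CM.
\]
\end{Lemma}

\subsection{Comparison}
Let $e=(\cos\omega,0,\sin\omega)$, a vector parallel to the wall. For $\delta>0$ we bend the cylinder $\mathcal C=\{x:\zeta\in\sB\}$ by setting
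\[
\cB=\Psi(\mathcal C),\qquad\Psi(x)=x-\delta^{1/4}|b|\,q(x'')\,e,\qquad q(x'')=\frac{|x''|^2}{1+|x''|^2}.
\]
The last step of the following proof is a calibration by a foliation, as in \cite{Cabre}.

\begin{Proposition}[comparison with the barrier]\label{prop:barrier}
There is $\delta=\delta(d,\omega_0,\alpha,\eta)>0$ with the following property. Let $b$ satisfy \eqref{eq:b}, let $b'=b+3\eta|b|$, and let $F\in\cS(\delta,\delta|b|)$. Assume that
\begin{gather}
\{x\in U_\omega\cap B_1:\ \im(e^{-ib'}\zeta)<-\delta|b|\}\subset F,\label{eq:H1}\\
\eps\int_{(D_0\setminus F)\setminus B_1}\frac{dy}{|y|^{d+1+2s}}\le\delta|b|.\label{eq:H2}
\end{gather}
Then $\cB\cap B_1\subset F$.
\end{Proposition}
\begin{proof}
Let $A=(\cB\setminus F)\cap B_1$. Since $\cB\setminus U_\omega\subset D_0$, we have $A\subset U_\omega$. We show in three steps that $|A|=0$.

\emph{Step 1: localization.} By \eqref{eq:phi-bounds}, we have $-4\eta|b|\le\vt-b'\le-\eta|b|$ on $[\eps,\infty)$, and $|\vt(\rho)-b'|\le C|b|\rho^{-1/2}$ on $(0,\eps)$. By \eqref{eq:b}, $\sin(\omega-b')\ge c$. Each $x\in\cB\cap U_\omega$ has the form
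\[
\zeta=\gamma(\tau)-\big(t+\delta^{1/4}|b|q(x'')\big)e^{i\omega},\qquad\tau>\tau_0,\quad t>0,
\]
and therefore
\begin{equation}\label{eq:below}
\im(e^{-ib'}\zeta)\le C|b|\sqrt\eps-c\big(|b|\tau+t+\delta^{1/4}|b|q(x'')\big).
\end{equation}
If $x\in A$, the left side is at least $-\delta|b|$ by \eqref{eq:H1}. Hence $\tau+t\le C\delta^{1/2}$ and $q(x'')\le C\delta^{1/4}$. For small $\delta$ this gives $A\subset B_{1/2}$, and $\tau\le1/2$ on $A$.

Inequality \eqref{eq:below} also gives $\cB\setminus D_0\subset\{0\le z\le C|b|(1+|x|)\}$. Together with \eqref{eq:H2}, this shows that the set $A'=(\cB\setminus F)\setminus B_1$ satisfies
\begin{equation}\label{eq:tail}
\eps L_s(\Phi(A),\Phi(A'))\le C\delta|b|\,|A|.
\end{equation}

\emph{Step 2: curvature of the leaves.} Away from the wall, the boundaries of the sets $\cB-te$, $t\in\mR$, foliate the space. Let $t(x)$ be the parameter of the leaf through $x$. Fix $x\in A$ and put $\Theta(y)=\Phi(\Psi(y)-t(x)e)$. Then $\Phi(x)=\Theta(y_0)$, where $y_0\in\partial\mathcal C$ lies over a point $\gamma(\tau)$ with $\tau_0<\tau\le1/2$. The map $\Theta$ satisfies \eqref{eq:Phi} with constants $C\delta^{1/4}$ and $\lambda=C\delta^{1/4}|b|$.

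Let $\Pi$ be the tangent half-space of $\mathcal C$ at $y_0$. At distance $r$ from $\Theta(y_0)$, the boundary of $\Theta(\Pi)$ is within $C\lambda\min\{r^2,r^{1+\alpha}\}$ of its tangent plane. Hence
\[
\overline H[\Theta(\Pi)](\Theta(y_0))\le C\lambda\eps\Big(\int_0^1r^{-2s}dr+\int_1^\infty r^{\alpha-1-2s}dr\Big)\le C\lambda.
\]
Moreover,
\[
H[\Theta(\mathcal C)](\Theta(y_0))=H[\Theta(\Pi)](\Theta(y_0))+2\eps\int\frac{(\chi_\Pi-\chi_{\mathcal C})(y)\,\det D\Theta(y)}{|\Theta(y)-\Theta(y_0)|^{d+1+2s}}\,dy.
\]
The last kernel equals $(1+O(\delta^{1/4}))|y-y_0|^{-d-1-2s}$. Integrating out $x''$ multiplies the planar quantities of Lemma~\ref{lem:curvature} by a factor between $c$ and $C$. Since $M\ge\eta|b|$, we obtain for small $\delta$
\begin{equation}\label{eq:leaf}
H[\Theta(\mathcal C)](\Phi(x))\le-cM+C\delta^{1/4}(M+|b|)\le-c|b|.
\end{equation}
The same computation gives $\overline H[\Theta(\mathcal C)](\Phi(x))\le C(M+1)$. This is bounded on $A$ because $\tau>\tau_0$.

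\emph{Step 3: calibration.} Let $E=\Phi(F)$, $\widetilde A=\Phi(A)$ and $\tilde t=t\circ\Phi^{-1}$. The curvature in \eqref{eq:leaf}, at a point $x\in\widetilde A$, is the limit as $r\to0$ of
\[
H_r(x)=\eps\int_{|y-x|>r}\frac{\sign(\tilde t(x)-\tilde t(y))}{|x-y|^{d+1+2s}}\,dy.
\]
By Step 2 these functions are uniformly bounded on $\widetilde A$. We integrate over $x\in\widetilde A$. The contribution of $y\in\widetilde A$ cancels by antisymmetry. If $y\in E^c\setminus(\widetilde A\cup\Phi(A'))$, then $y\notin\Phi(\cB)$, so $\tilde t(y)\le0<\tilde t(x)$ and the sign is $+1$. Elsewhere the sign is at least $-1$. Letting $r\to0$ and using \eqref{eq:leaf}, \eqref{eq:add} and \eqref{eq:tail}, we find
\[
-c|b|\,|A|\ge\eps\big(L_s(\widetilde A,E^c\setminus\widetilde A)-L_s(\widetilde A,E)-2L_s(\widetilde A,\Phi(A'))\big)\ge-C\delta|b|\,|A|.
\]
For small $\delta$ this forces $|A|=0$.
\end{proof}

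\begin{Corollary}[behavior at the edge]\label{cor:edge}
Under the hypotheses of Proposition~\ref{prop:barrier}:
\begin{enumerate}
\item[(a)] if $b>0$, then $U_\omega\cap B_{c\tau_0}\subset F$;
\item[(b)] if $b<0$ and $r\le1$, then $\{z<-C|b|\sqrt{r+\eps}\}\cap B_r\subset F$.
\end{enumerate}
\end{Corollary}
\begin{proof}
By \eqref{eq:chord}, the arc $\gamma((\tau_0,\infty))$ avoids a disc of radius $c\tau_0$ about the origin. If $b>0$, then $\sB$ contains the half of this disc that lies in $U_\omega$. Since $|\Psi(x)-x|\le\pi|x|^2$, (a) follows.

For (b), a point of $(U_\omega\cap B_r)\setminus\cB$ has the form used in Step 1, now with $t\le0$. Its distance to the wall is at most $r$, so $\tau\le Cr+\eps$. By \eqref{eq:phi-bounds}, $z\ge\im\gamma(\tau)-|b|r^2\ge-C|b|\sqrt{r+\eps}$. Outside $U_\omega$ we have $F=D_0$.
\end{proof}

\begin{Remark}[solutions close to a wedge]\label{rem:apply}
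Let $F_k\in\cS(\delta_k,\delta_k)$ with $\delta_k\to0$, $\omega_k\to\omega$ and $F_k\to W_\beta$ uniformly. Fix $b,\eta$ such that $0<|b|<(1-4\eta)|b^\w|$ and $b'<\beta$. Then Proposition~\ref{prop:barrier} applies to $F_k$ for large $k$. Indeed, the sets in \eqref{eq:H1} eventually lie in a fixed compact subset of the interior of $W_\beta$, and the left side of \eqref{eq:H2} is $O(\eps_k)$.
\end{Remark}

\section{The size of stickiness}\label{sec:size}

By Lemma~\ref{lem:compact} with $V=U$ and $Z=D$, solutions of order $s_k\to\frac12$ converge along a subsequence to a solution $E_*$ of the classical problem \eqref{eq:classical}. The next theorem shows that $E_*$ determines the whole boundary layer.

\begin{Theorem}[size of stickiness and boundary layer]\label{thm:law}
Assume \eqref{eq:assumptions}. Let $E_k$ be solutions of order $s_k\to\frac12$ with $E_k\to E_*$ in $L^1_{\rm loc}$, and let $p_k\to p$ in $\Gamma$. Then $(E_*-p)/\rho$ converges in $L^1_{\rm loc}$, as $\rho\to0$, to a wedge $W_{\beta_*}$, and the following statements hold.
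\begin{enumerate}
\item[(a)] The size of stickiness satisfies
\begin{equation}\label{eq:kappa}
\lim_{k\to\infty}J_{E_k}(p_k)^{1-2s_k}=\kappa(p):=\frac{\sin^2(\beta_*/2)}{\sin^2(\beta_*^\w/2)}.
\end{equation}
For large $k$, near $p_k$ we have $E_k=D\cup U$ if $\beta_*>0$, and $E_k=D\setminus U$ if $\beta_*<0$.
\item[(b)] If $r_k\to0$ and $r_k^{1-2s_k}\to\ell\in(0,1]$, then $(E_k-p_k)/r_k\to W_{\beta_\ell}$ uniformly, where $\beta_\ell$ has the sign of $\beta_*$ and
\[
\sin^2\frac{\beta_\ell}2=\min\Big\{\frac1\ell\sin^2\frac{\beta_*}2,\ \sin^2\frac{\beta_*^\w}2\Big\}.
\]
\end{enumerate}
\end{Theorem}
\begin{proof}
We choose frames at $p_k$ that converge to the frame at $p$. Let $F_k^\rho$ be the normalized solution that Lemma~\ref{lem:straight} associates with $E_k$, $p_k$ and $\rho$.

\emph{Step 1: a fixed initial scale.} Take any sequence $\rho_j\to0$. Choose $k_j\to\infty$ such that, for all $k\ge k_j$, the sets $(E_k-p_k)/\rho_j$ and $(E_*-p)/\rho_j$ differ in $B_j$ by measure at most $1/j$. By Corollary~\ref{cor:wedge}, along a subsequence $F^{\rho_j}_{k_j}$ converges to a wedge $W_{\beta_*}$. Hence $(E_*-p)/\rho_j\to W_{\beta_*}$. Applying the same corollary again, $F^{\rho_j}_{k_j'}\to W_{\beta_*}$ uniformly for every choice of indices $k_j'\ge k_j$.

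Fix $b,\eta$ as in Remark~\ref{rem:apply}, with $\beta=\beta_*$. Then there is a $j$ such that Proposition~\ref{prop:barrier} applies to $F_k^{\rho_j}$ for all $k\ge k_j$. Otherwise we could choose each $k_j'$ so that it fails, contrary to that remark. We fix such a scale $\rho=\rho_j$.

If $\beta_*>\omega-\pi$, we can take $(b,\eta)$ arbitrarily close to $(\beta_*,0)$. When $\beta_*>0$ we use $b=(1-5\eta)\beta_*$. When $\beta_*\le0$ we take $b$ slightly smaller than $\beta_*$, and then $\eta$ small.

\emph{Step 2: proof of (b).} Let $\tilde r_k=r_k/\rho$, so that $\tilde r_k^{\,\eps_k}\to\ell$. By \eqref{eq:phi}, for each $\tau>0$ the angle $\vt_k(\tilde r_k\tau)$ of the $k$-th barrier converges to the angle $b_\ell$ that has the sign of $b$ and satisfies
\[
\sin^2(b_\ell/2)=\min\{\ell^{-\mu}\sin^2(b/2),\ \sin^2(b^\w/2)\}.
\]
Thus the curves $\gamma_k(\tilde r_k\,\cdot)/\tilde r_k$ converge locally uniformly to the boundary of $W_{b_\ell}$. The maps $\Psi_k$ and $\Phi_k$, rescaled by $\tilde r_k$, converge to the identity. Using \eqref{eq:chord} and Proposition~\ref{prop:barrier}, we conclude that every compact subset of the interior of $W_{b_\ell}$ lies in $(E_k-p_k)/r_k$ for large $k$.

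Since $b_\ell\to\beta_\ell$ as $(b,\eta)\to(\beta_*,0)$, the same holds for $W_{\beta_\ell}$. If $\beta_*=\omega-\pi$, this inclusion follows from the exterior condition alone. Remark~\ref{rem:symmetry} gives the corresponding statement for the complements, and (b) is proved.

Taking $r_k=\eps_k$, we have $\ell=1$ and $\beta_\ell=\beta_*$. Hence $\beta_*$ does not depend on the sequence $\rho_j$, and the blow-up of $E_*$ at $p$ is unique.

\emph{Step 3: proof of (a).} Suppose $\beta_*>0$. By Corollary~\ref{cor:edge}(a), $E_k$ contains $U\cap B_{c\rho\tau_0}(p_k)$. In view of \eqref{eq:tau0},
\[
\liminf_{k\to\infty}J_{E_k}(p_k)^{\eps_k}\ge\Big(\frac{\sin^2(b/2)}{\sin^2(\omega/2)}\Big)^{1/\mu},
\]
and the right side tends to $\kappa(p)$ as $\eta\to0$. The case $\beta_*<0$ is symmetric, and for $\beta_*=0$ the lower bound is trivial.

The upper bound is trivial if $\kappa(p)=1$. Otherwise take $\kappa(p)<\ell<1$ and $r_k=\ell^{1/\eps_k}$. Then $\omega-\pi<\beta_\ell<\omega$, so a face of $W_{\beta_\ell}$ crosses $U_\omega$. By (b), $\partial E_k\cap U$ meets $B_{r_k}(p_k)$ for large $k$. Therefore $J_{E_k}(p_k)^{\eps_k}\le\ell$, and we let $\ell\to\kappa(p)$.
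\end{proof}

\begin{Remark}[uniformity and extreme cases]
Since the sequence $p_k$ is arbitrary, $\kappa$ is continuous and the convergence in \eqref{eq:kappa} is uniform on $\Gamma$. We have $\kappa=0$ exactly where $\partial E_*$ is tangent to the datum. We have $\kappa=1$ exactly where it is tangent to the container, which includes the points where the classical surface itself sticks.
\end{Remark}

We now return to graphs. We write $Q(\pmb a)=\sqrt{1+|\pmb a|^2}$ and denote by $n$ the inner unit normal of $\partial\Omega$. The function $u_s|_\Omega$ extends continuously to $\overline\Omega$ \cite{DSV16}. The jump $j_s$ is the difference between this extension and $g$ on $\partial\Omega$.

\begin{Corollary}[jump of nonlocal minimal graphs]\label{cor:graph}
Let $\Omega$ be a bounded $C^{1,1}$ domain and let $g\in C^{1,1}(\mRd)$ have compact support. Suppose that the classical minimal surface equation has a solution $u_*\in C^2(\Omega)\cap C^1(\overline\Omega)$ with $u_*=g$ on $\partial\Omega$. Then, uniformly on $\partial\Omega$,
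\[
\lim_{s\to\frac12^-}|j_s|^{1-2s}=\frac{Q(\nabla u_*)Q(\nabla g)-1-\nabla u_*\cdot\nabla g}{Q(\nabla u_*)\,\big(Q(\nabla g)\mp\partial_ng\big)},
\]
with the upper sign where $\partial_n(u_*-g)\ge0$. On compact subsets of $\{\partial_n(u_*-g)\ne0\}$, the jump $j_s$ has the sign of $\partial_n(u_*-g)$ for all $s$ close to $1/2$.
\end{Corollary}
\begin{proof}
Truncation gives $|u_s|\le\|g\|_{L^\infty}$. Hence any limit $E_*$ is the subgraph of a bounded function $u$. By \eqref{eq:classical}, $u$ minimizes $\int_\Omega\sqrt{1+|Du|^2}+\int_{\partial\Omega}|u-g|$. The divergence-free field $\nabla u_*/Q(\nabla u_*)$ has length less than $1$ on $\overline\Omega$, and testing with it shows that $u_*$ is the only minimizer.

We have $\cos\beta_*=\nu_*\cdot\nu_g$ and $\cos\omega=\partial_ng/Q(\nabla g)$, and $\beta_*$ has the sign of $\partial_n(u_*-g)$. Thus the displayed quotient equals $\kappa$, which is also the right side of \eqref{eq:law}, and $\kappa<1$.

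Let $p_k=(x_k,g(x_k))\to p$ with $x_k\in\partial\Omega$. Since $|j_{s_k}(x_k)|\ge J_{E_k}(p_k)$, Theorem~\ref{thm:law}(a) gives the lower bound and the sign. For the upper bound take $\kappa(p)<\ell<1$ and $r_k=\ell^{1/\eps_k}$. The vertical unit vector $v$ of the cylinder has $\arg\zeta=\omega$. Hence $v$ is interior to the complement of $W_{\beta_\ell}$, and $-v$ is interior to $W_{\beta_\ell}$. By Theorem~\ref{thm:law}(b), a neighborhood of $p_k+r_kv$ lies outside $E_k$ and a neighborhood of $p_k-r_kv$ lies inside. Thus $|j_{s_k}(x_k)|\le r_k$.
\end{proof}

\section{Boundary regularity}\label{sec:regularity}

We now keep $s$ fixed and close to $1/2$. We use the following two interior estimates, whose constants do not depend on $s\in[1/4,1/2)$.
\begin{enumerate}
\item[(I)] There are $\eps_\flat,c,C>0$, depending only on $d$, with the following property. If $E$ is $s$-minimal in $B_1$ and $\partial E\cap B_1\subset\{|z|\le\eps_\flat\}$, then $\partial E\cap B_c$ is a smooth graph in the $z$ direction with slope at most $C$, and $H[E]=0$ on it. The graph property is \cite[Theorem 1]{CV13}, and applying it in all nearby directions bounds the slope. Smoothness follows from \cite{BFV,FV}, and the equation from \cite{CRS}.
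\item[(II)] Let $f$ be bounded on $\mRd$ and smooth in $B_1$. Suppose that, for $x\in B_1$,
\[
\Big|\eps\int_{\mRd}\big(f(x+h)+f(x-h)-2f(x)\big)\frac{K(x,h)}{|h|^{d+1+2s}}\,dh\Big|\le1,
\]
where $K$ is even in $h$ and $0<c_0\le K\le1$. Then $f$ has a H\"older bound in $B_{1/2}$ that depends only on $d$, $c_0$ and $\|f\|_{L^\infty}$ \cite[Theorem 12.1]{CS}.
\end{enumerate}

Let $w(x)=\max\{1,|x|\}^{1+\alpha}$. We say that $F$ is \emph{$a$-flat} if
\[
\{z<-a\,w(x)\}\subset F\subset\{z<a\,w(x)\}.
\]
This is a condition on $F\cap\overline B_{a^{-1/\alpha}}$ only. A normalized solution is \emph{sticky} if it contains, or is disjoint from, $U_\omega\cap B_r$ for some $r>0$.

\begin{Lemma}[improvement of flatness]\label{lem:flat}
There is $\delta_1=\delta_1(d,\omega_0,\alpha)>0$ with the following property. If $0<a\le\delta_1$ and $F\in\cS(\delta_1,\delta_1a)$ is centered and $a$-flat, then either $F$ is sticky or $2F$ is $2^{-\alpha}a$-flat.
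\end{Lemma}
\begin{proof}
Otherwise there are counterexamples $F_k\in\cS(\delta_k,\delta_ka_k)$ with $a_k\le\delta_k\to0$. Let $E_k=\Phi_k(F_k)$. Since $|\Phi_k(x)-x|\le\delta_k\min\{a_k|x|^{1+\alpha},|x|\}$, the sets $E_k$ are $2a_k$-flat for large $k$. We use Proposition~\ref{prop:barrier} with $\eta=1/8$, and $\delta$ denotes the corresponding constant. Flatness gives, for every bounded set of points $x$ and every $r>0$,
\begin{equation}\label{eq:flat-tail}
\int_{((F_k\triangle D_0)\cup(E_k\triangle D_0))\setminus B_r(x)}\frac{dy}{|x-y|^{d+1+2s_k}}=O(a_k).
\end{equation}

\emph{Step 1: the edge.} Let $x_0$ be a point of the edge with $|x_0|\le R$. We apply Proposition~\ref{prop:barrier} to $F_k-x_0$ with $b=-Na_k$, where $N=2(R+1)^{1+\alpha}/\delta$. In $U_{\omega_k}$ we have $x_1\ge-C|z|$. Hence, for large $k$, the points in \eqref{eq:H1} satisfy $z<-\delta|b|/2$, and \eqref{eq:H1} follows from flatness. Condition \eqref{eq:H2} follows from \eqref{eq:flat-tail}, because $\eps_k\to0$. Corollary~\ref{cor:edge}(b) and Remark~\ref{rem:symmetry} now show that, for $r\le1$,
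\begin{equation}\label{eq:modulus}
(F_k\triangle D_0)\cap B_r(x_0)\subset\{|z|\le C_R\,a_k\sqrt{r+\eps_k}\}.
\end{equation}

\emph{Step 2: the interior.} Write $x'=(x_1,x'')$ and fix $x_0'$ with positive first coordinate. By (I), there is $\rho>0$ such that, for large $k$, the surface $\partial E_k$ is near $(x_0',0)$ the graph of a smooth function $u_k$ on $B_{3\rho}(x_0')$ with $|\nabla u_k|\le C$. Also $|u_k|\le Ca_k$.

In the equation $H[E_k]=0$ at $(x',u_k(x'))$ we subtract the half-space $\{z<u_k(x')\}$. We integrate in $z$ near the point and use \eqref{eq:flat-tail} elsewhere. For $x'\in B_{2\rho}(x_0')$ this gives
\begin{equation}\label{eq:EL}
\eps_k\,\mathrm{P.V.}\int_{|h|<\rho}G_{s_k}\Big(\frac{u_k(x'+h)-u_k(x')}{|h|}\Big)\frac{dh}{|h|^{d+2s_k}}=O(\eps_ka_k).
\end{equation}
We pair $h$ with $-h$ and use that $G_{s_k}$ is odd, together with the mean value theorem. Then \eqref{eq:EL} becomes an equation of the type in (II) for $f_k=u_k/a_k$, extended by zero. For $|h|<\rho$ the coefficient $K$ is a value of $G_{s_k}'$ at a bounded argument, and we set $K=1$ for $|h|\ge\rho$ at the cost of an error $O(\eps_k)$. By (II) and a diagonal argument, a subsequence of $f_k$ converges locally uniformly in $\{x_1>0\}$ to a function $f$.

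The limit is harmonic. Indeed, suppose that a quadratic polynomial $P$ touches $f$ strictly from above. Then a vertical translate of $P$ touches $f_k$ from above, in a ball of fixed radius $r$, at a nearby point. At that point we replace $u_k$ by $a_kP$ in the part $|h|<r$ of \eqref{eq:EL}, which can only increase the integral. The remaining part is $O(\eps_ka_k)$. We divide by $a_k$ and let $k\to\infty$. Since $G_{s_k}'(0)=1$ and $\eps_k\int_0^rt^{-2s_k}dt\to1$, we obtain $\Delta P\ge0$. Touching from below is symmetric.

By \eqref{eq:modulus}, $f$ extends continuously by zero to $\{x_1=0\}$. Moreover $|f|\le2\max\{1,|x'|\}^{1+\alpha}$. Odd reflection and Liouville's theorem give $f=\sigma x_1$ for some $\sigma\in\mR$.

\emph{Step 3: the dichotomy.} We combine Step 2, estimate \eqref{eq:modulus} and the exterior condition. For every $\xi>0$ and all large $k$ they give
\begin{equation}\label{eq:trap}
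\{z<a_k(\sigma x_1^+-\xi)\}\subset F_k\subset\{z<a_k(\sigma x_1^++\xi)\}\quad\text{in }B_1.
\end{equation}
If $\sigma=0$, we take $\xi=2^{-1-\alpha}$. Together with the $a_k$-flatness outside $B_1$, this shows that $2F_k$ is $2^{-\alpha}a_k$-flat.

If $\sigma>0$, we take $b=\sigma a_k/2$, so that $\tan b'\le\sigma a_k$ for large $k$. Then \eqref{eq:trap} with $\xi=\delta\sigma/2$ gives \eqref{eq:H1}, and \eqref{eq:flat-tail} gives \eqref{eq:H2}. Also $F_k\in\cS(\delta,\delta b)$ for large $k$. By Corollary~\ref{cor:edge}(a), $F_k$ is sticky. The case $\sigma<0$ is symmetric. Each case contradicts the choice of $F_k$.
\end{proof}

\begin{Lemma}[absence of singular points]\label{lem:smooth}
There is $\delta_2=\delta_2(d,\omega_0)>0$ such that, if $F\in\cS(\delta_2,1)$, then $\partial\Phi(F)$ is smooth in $\Phi(U_\omega\cap B_1)$.
\end{Lemma}
\begin{proof}
Otherwise there are $F_k\in\cS(\delta_k,1)$, with $\delta_k\to0$, and points $x_k\in\partial F_k\cap U_{\omega_k}\cap B_1$ such that $\Phi_k(x_k)$ is singular. Let $r_k$ be the distance from $x_k$ to the wall. We dilate by $1/r_k$ and pass to a subsequence. If the distance from $x_k$ to the edge is $O(r_k)$, we center the dilation at the nearest point of the edge, and Corollary~\ref{cor:wedge} applies. If not, we center it at the nearest point of the wall, and Lemmas~\ref{lem:compact} and~\ref{lem:halfspace}(b) apply.

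In both cases the rescaled sets converge uniformly to a set $F$, and the rescaled points converge to a point $x\in\partial F$ at distance $1$ from the wall. In $B_1(x)$ the boundary $\partial F$ is a hyperplane. Since $D\Phi_k\to I$ uniformly, (I) applies at $\Phi_k(x_k)$ for large $k$, a contradiction.
\end{proof}

\begin{Theorem}[boundary regularity]\label{thm:regularity}
Let $d\ge1$, $\omega_0\in(0,\pi/2)$ and $\alpha\in(0,1)$. There is $s_0=s_0(d,\omega_0,\alpha)<1/2$ with the following property. If $U,D$ satisfy \eqref{eq:assumptions}, there are $r_0,C>0$ such that every solution $E$ of any order $s\in[s_0,1/2)$ satisfies:
\begin{enumerate}
\item[(a)] every $p\in\Gamma$ is either sticky, or else, in the frame at $p$,
\[
\{z<-C|x|^{1+\alpha}\}\subset E-p\subset\{z<C|x|^{1+\alpha}\}\quad\text{in }B_{r_0};
\]
\item[(b)] $\partial E\cap U$ is a smooth hypersurface within distance $r_0$ of $\Gamma$.
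\end{enumerate}
\end{Theorem}
\begin{proof}
We claim that there is $\delta_3\le\min\{\delta_1^2,\delta_2\}$ such that every $F\in\cS(\delta_3,\delta_3)$ is sticky or $\delta_1$-flat. If not, Corollary~\ref{cor:wedge} yields counterexamples $F_k\in\cS(\delta_k',\delta_k')$, with $\delta_k'\to0$, that converge uniformly to a wedge $W_\beta$. If $\beta=0$, then $F_k$ is $\delta_1$-flat for large $k$. If $\beta>0$, Remark~\ref{rem:apply} with $\eta=1/8$ and $b=\beta/3$, followed by Corollary~\ref{cor:edge}(a), shows that $F_k$ is sticky. The case $\beta<0$ is symmetric. This proves the claim.

Define $s_0$ by $1-2s_0=\delta_3$, and let $\rho=\min\{\rho_0,\delta_3^3\}$. By Lemma~\ref{lem:straight}, $(E-p)/\rho=\Phi(F)$ with a centered $F\in\cS(\delta_3,\delta_3)$. Part (b) follows from Lemma~\ref{lem:smooth}.

For (a), suppose that $p$ is not sticky. Then $F$ is $\delta_1$-flat. Put $a_j=2^{-j\alpha}\delta_1$. By Remark~\ref{rem:symmetry}, $2^jF\in\cS(\delta_1,\delta_1a_j)$, and Lemma~\ref{lem:flat} shows inductively that $2^jF$ is $a_j$-flat for every $j$. This means that
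\[
\{z<-\delta_1|x|^{1+\alpha}\}\subset F\subset\{z<\delta_1|x|^{1+\alpha}\}.
\]
Since $|\Phi(x)-x|\le|x|^{1+\alpha}$, part (a) follows.
\end{proof}

\section{Numerical experiments revisited}\label{sec:numerics}

The experiments in \cite[Section 6]{BLN19} take place in the planar annulus $\Omega=B_1\setminus\overline B_{1/2}$, with $g=0$ outside $B_1$ and $g=0.4$ in $\overline B_{1/2}$. The computed graphs suggest a jump on the inner circle for small $s$. On the outer circle the jump appears to be small or zero.

Corollary~\ref{cor:graph} applies after extending $g$ smoothly to $\Omega$. The classical solution is the catenoid
\[
u_*(x)=c\,\big(\arcosh(1/c)-\arcosh(|x|/c)\big),
\]
where $c\approx0.431$ is determined by the value on the inner circle. Since $\nabla g=0$ on $\partial\Omega$, we obtain
\[
\lim_{s\to\frac12^-}|j_s(x)|^{1-2s}=1-\sqrt{1-\frac{c^2}{|x|^2}}\approx
\begin{cases}0.49&\text{if }|x|=1/2,\\ 0.098&\text{if }|x|=1.\end{cases}
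\]
Thus, for all $s$ close to $1/2$, the graph jumps on \emph{both} circles. The jump on the outer circle is exponentially smaller than the one on the inner circle, which agrees with the computed pictures.

\begin{Remark}[resolution of stickiness]
By Theorem~\ref{thm:law}(b), the shape of the exact solution at the scale $h$ of a boundary element is governed by $h^{1-2s}$. If $h^{1-2s}\to1$, it has the classical contact angle at that scale. The wall becomes visible only when $h^{1-2s}$ drops to $\kappa$, and for $\kappa<1$ this requires exponentially small elements. On the other hand, \eqref{eq:law} gives the exponential order of the jump from the classical solution alone. These statements concern exact solutions and the limit $s\to\frac12^-$. We make no claim about the discretization error.
\end{Remark}

\appendix

\section{Compactness: proof of Lemma~\ref{lem:compact}}\label{app:compactness}

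We pull the energies back by $\Phi_k$ and multiply them by $\eps_k$. The resulting kernels are
\[
K_k(x,y)=(1+o(1))\,\eps_k|x-y|^{-d-1-2s_k},
\]
uniformly in $x,y$. We write $[A](x,y)=|\chi_A(x)-\chi_A(y)|$ and use two known facts, for a ball $B$ and a dimensional constant $c_d$.
\begin{itemize}
\item If $\iint_{B\times B}[A_k]K_k$ is bounded, then $A_k$ is precompact in $L^1_{\rm loc}(B)$, and every limit $A$ satisfies $c_dP(A,B)\le\liminf\iint_{B\times B}[A_k]K_k$ along the converging subsequence \cite{ADM}.
\item If $A$ has locally finite perimeter, then $\iint_{B\times B}[A]K_k\to c_dP(A,B)$ \cite{Davila}.
\end{itemize}

\emph{Convergence in $L^1_{\rm loc}$.} Comparing $F_k$ with $F_k\setminus(V\cap B)$ bounds the interactions that involve $V\cap B$. The remaining interactions in $B\times B$ involve only $Z$. Hence $\iint_{B\times B}[F_k]K_k\le C(B)$, and a subsequence converges to a set $F$ of locally finite perimeter.

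\emph{Minimality.} Let $F'$ have locally finite perimeter and satisfy $F'\triangle F\subset V\cap B_R$. Let $\chi$ be a smooth, radially nonincreasing cutoff, equal to $1$ in $B_{R+1}$ and supported in $B_{R+2}$. For large $k$, the function $v=\chi\chi_{F'}+(1-\chi)\chi_{F_k}$ equals $\chi_{F_k}$ outside $V\cap B_{R+2}$. Its superlevel sets are competitors for $F_k$. By the coarea formula, its fractional energy is therefore at least that of $\chi_{F_k}$. Since
\[
|v(x)-v(y)|\le\chi(x)[F'](x,y)+(1-\chi(x))[F_k](x,y)+|\chi(x)-\chi(y)|\,\chi_{F'\triangle F_k}(y),
\]
we obtain
\[
\iint\chi(x)[F_k]K_k\le\iint\chi(x)[F']K_k+\int_{F'\triangle F_k}\int|\chi(x)-\chi(y)|K_k\,dx\,dy.
\]
The last inner integral is at most $C(1+|y|)^{-d-3/2}$, and it is $O(\eps_k)$ for $y\in B_R$. Outside $B_R$ we have $F'\triangle F_k=F\triangle F_k$. Hence the last term tends to zero.

We write $\chi$ as an integral of the characteristic functions of its superlevel sets, which are balls, and apply the two facts above. This gives $\int\chi\,d|D\chi_F|\le\int\chi\,d|D\chi_{F'}|$, which implies \eqref{eq:classical}.

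\emph{Uniform convergence.} We use the density argument of \cite{CRS}, with constants independent of $s$ as in \cite{CV11}. Suppose that $B_{2\rho}(x)\subset F$ with $\rho\le1$. Then $B_{2\rho}(x)\setminus F_k\subset V$ for large $k$. For $r\le\rho$ let
\[
A_r=B_r(\Phi_k(x))\setminus\Phi_k(F_k),\qquad v(r)=|A_r|.
\]
Inequality \eqref{eq:add} applies to $A_r$. Combining it with the fractional isoperimetric inequality, in the uniform form of \cite{MS}, we get
\[
c\,v(r)^{1-\frac{2s_k}{d+1}}\le\eps_kL_{s_k}(A_r,A_r^c)\le2\eps_kL_{s_k}\big(A_r,B_r(\Phi_k(x))^c\big)\le C\eps_k\int_0^r\frac{v'(t)\,dt}{(r-t)^{2s_k}}.
\]
If $v(\rho)\le1$, integration in $r$ yields
\[
(r_2-r_1)\,v(r_1)^{1-\frac1{2(d+1)}}\le C\,v(r_2),\qquad0<r_1<r_2\le\rho.
\]
Iterating with the radii $\frac\rho2(1+2^{-j})$ shows that $v(\rho/2)=0$ once $v(\rho)\le c(d,\rho)$. This holds for large $k$ by the $L^1$ convergence. Thus $B_{\rho/4}(x)\subset F_k$ for large $k$. The complements are treated in the same way. \qed

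\section{Curvature of the profile: proof of Lemma~\ref{lem:curvature}}\label{app:curvature}

Fix $\tau\in(\tau_0,1/2]$ and write $\phi=|\vp(\tau)|$ and $T=\tan(\vp(\tau)/2)$. Thus $M=\eps\phi\tau^{-2s}+\Lambda$ and $\Lambda\le\phi/4$. By \eqref{eq:phi-bounds}, for almost every $\rho>0$,
\begin{equation}\label{eq:derivative}
|\vt'(\rho)|\le C\frac{\eps\phi}{\rho}\max\{1,(\tau/\rho)^{1/2}\}+\Lambda\chi_{(0,1)}(\rho).
\end{equation}
If $\tau\ge\eps^4$, then $\tau^\eps=1+o(1)$. If $\tau<\eps^4$, then $\Lambda\le\eps^2\phi\tau^{-2s}$. In either case
\begin{equation}\label{eq:Lambda}
\Lambda(1-\tau^\eps)=o(1)M.
\end{equation}

The outer normal of $\sB$ is $i\gamma'$. The divergence theorem, applied to the field $(y-\gamma(\tau))|y-\gamma(\tau)|^{-2-2s}$, gives
\begin{equation}\label{eq:boundary-integral}
sH[\sB](\gamma(\tau))=\eps\int_\mR\frac{N(t)\,dt}{|\gamma(t)-\gamma(\tau)|^{2+2s}},\qquad N(t)=\int_\tau^t\sin(\vt(\rho)-\vt(t))\,d\rho.
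\end{equation}
For $t>0$, let $I_t$ be the interval between $\tau$ and $t$. Then
\begin{equation}\label{eq:N}
|N(t)|\le\int_{I_t}|\rho-\tau|\,|\vt'(\rho)|\,d\rho.
\end{equation}
We split the right side of \eqref{eq:boundary-integral} as $H_1+H_2+H_3$, according to the ranges $t<0$, $|t-\tau|\le\eps\tau$, and the rest.

\emph{Step 1: the datum.} For $t<0$ we have $N(t)=-\im\gamma(\tau)$. Hence
\[
H_1=-\eps\tau^{-2s}\,Y(\gamma(\tau)/\tau),\qquad Y(\zeta)=\im\zeta\int_0^\infty|\zeta+r|^{-2-2s}dr.
\]
Both $\gamma(\tau)/\tau$ and $e^{i\vp(\tau)}$ lie in the convex hull of the unit arc from $1$ to $e^{ib^\w}$. This set is at distance at least $c$ from $(-\infty,0]$, so $Y$ is Lipschitz on it. Moreover,
\[
|\gamma(\tau)-\tau e^{i\vp(\tau)}|\le\int_0^\tau\rho|\vp'(\rho)|\,d\rho+\Lambda\tau^2\le C\tau(\eps\phi+\Lambda\tau).
\]
Since $\int_0^\infty(1+2r\cos\vp+r^2)^{-3/2}dr=(1+\cos\vp)^{-1}$, we have $Y(e^{i\vp(\tau)})=T+O(\eps\phi)$. Therefore
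\[
H_1=-\eps T\tau^{-2s}+o(1)M.
\]

\emph{Step 2: the near part.} On $\{|t-\tau|\le\eps\tau\}$ the oscillation of $\vt$ is $o(1)$. Thus $|\gamma(t)-\gamma(\tau)|=(1+o(1))|t-\tau|$ and
\[
N(t)=-\int_{I_t}|\rho-\tau|\,\vt'(\rho)\,d\rho+o(1)\Big(\frac{\eps\phi}\tau+\Lambda\Big)|t-\tau|^2.
\]
Let $m_+$ and $m_-$ be the essential infima of $\vt'$ on the right and left halves of this interval. Since $\eps\int_0^{\eps\tau}h^{-2s}dh=(\eps\tau)^\eps=(1+o(1))\tau^\eps$, we get $H_2\le-\frac12(m_++m_-)\tau^\eps+o(1)M$. We claim that
\begin{equation}\label{eq:m}
\tfrac12(m_++m_-)\ge-\mu\eps T/\tau+\Lambda-o(1)\,\eps\phi/\tau.
\end{equation}
On the interval we have $\rho^{-1}\tan(\vp(\rho)/2)=(1+o(1))T/\tau$. If the interval lies in $(\tau_0,1)$, then \eqref{eq:m} follows from the equation for $\vp$, because $m=\mu$ when $T>0$ and $m\ge\mu$ when $T<0$.

Otherwise the right half lies in $(\tau_0,2\tau_0)$. Then $\tau<\eps^4$, so $\Lambda=o(1)\eps\phi/\tau$. Recall that $\vt'=0$ on $(0,\tau_0)$. If $b>0$, this is larger than $-\mu\eps T/\tau$, and \eqref{eq:m} still holds. If $b<0$, then $m_-\ge0$ and $m_+\ge(3+o(1))\eps|T|/\tau$, and \eqref{eq:m} holds because $\mu<3/2$.

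From \eqref{eq:m} and \eqref{eq:Lambda} we conclude that
\[
H_2\le\mu\eps T\tau^{-2s}-\Lambda+o(1)M.
\]

\emph{Step 3: the remaining part.} By \eqref{eq:derivative} and \eqref{eq:N},
\[
|N(t)|\le C\begin{cases}
\eps\phi\tau(\tau/t)^{1/2}+\Lambda\tau^2&\text{if }0<t<\tau/2,\\
(\eps\phi/\tau+\Lambda)|t-\tau|^2&\text{if }\tau/2\le t\le2\tau,\\
\eps\phi t+\Lambda\min\{t,1\}^2&\text{if }t>2\tau.
\end{cases}
\]
Using \eqref{eq:chord}, the three ranges contribute at most $C\eps M$, $C(1-\eps^\eps)M$ and $C\eps M+C\Lambda(1-\tau^\eps)$, respectively. Hence $H_3=o(1)M$ by \eqref{eq:Lambda}.

Finally, $(\mu-1)T=-\eta|T|$ and $|T|\ge\phi/2$. Adding the three steps gives
\[
sH[\sB](\gamma(\tau))\le-\eta\eps|T|\tau^{-2s}-\Lambda+o(1)M\le-\tfrac\eta4M.
\]

\emph{Step 4: the absolute curvature.} Let $\Pi$ be the tangent half-plane at $\gamma(\tau)$. Define the nondecreasing function
\[
\psi(h)=(\eps\phi/\tau+\Lambda)h\ \text{ for }h\le\tau/2,\qquad\psi(h)=\phi\ \text{ for }h>\tau/2.
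\]
For $h=|t-\tau|$, the bounds \eqref{eq:derivative} and \eqref{eq:phi-bounds} give
\[
\dist(\gamma(t),\partial\Pi)\le\Big|\int_\tau^t|\vt(\rho)-\vt(\tau)|\,d\rho\Big|\le Ch\psi(h).
\]
By \eqref{eq:chord}, the curve thus lies in the set $X=\{\zeta:\dist(\zeta,\partial\Pi)\le Cr\psi(Cr)\}$, where $r=|\zeta-\gamma(\tau)|$. A point outside $X$ is joined to $\gamma(\tau)$ by an open segment that avoids $X$ and is transversal to $\partial\Pi$. Such a point lies in $\sB$ if and only if it lies in $\Pi$. Therefore $\sB\triangle\Pi\subset X$, and
\[
\overline H[\sB](\gamma(\tau))\le C\eps\int_0^\infty\frac{\psi(Cr)}{r^{1+2s}}\,dr\le C\Big(\frac{\eps\phi}\tau+\Lambda\Big)\tau^\eps+C\eps\phi\tau^{-2s}\le CM.\qquad\qed
\]

\end{document}
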